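\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathfrak d}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Anisotropic NLS: Large data of critical regularity]{The Schr\"odinger equation with anisotropic higher-order dispersion: Large initial data of critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35B40}
\keywords{global well-posedness, scattering, anisotropic dispersion}

\begin{document}
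\begin{abstract}
We study the mass-critical nonlinear Schr\"odinger equation with defocusing second-order dispersion in some directions and polynomial dispersion of order at least three in the others. If the effective dimension exceeds two, all $L^2$ data give rise to global solutions which scatter. The higher-order terms may have any sign, so the energy need not be coercive. The ingredients are i) an inverse Strichartz estimate obtained from the Schr\"odinger equation in fewer variables, ii) a long-time endpoint Strichartz estimate for differences in one direction, and iii) an interaction Morawetz estimate in that direction alone.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
We consider the Cauchy problem
\begin{equation}\label{eq:NLS}
\begin{split}
i\partial_tu+\Delta_xu-\sum_{j=1}^bP_j(D_{y_j})u&=|u|^\alpha u\quad\text{in }\R\times\R^d,\\
u(0,\cdot)&=u_0\quad\text{on }\R^d.
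\end{split}
\end{equation}
Here $z=(x,y)\in\R^a\times\R^b=\R^d$ with $a,b\ge1$, $D_{y_j}=-i\partial_{y_j}$, and $P_j$ is a real polynomial of degree $m_j\ge3$.

Equations of this form describe light in fiber arrays, and optical pulses for which third- or fourth-order dispersion cannot be neglected, see \cite{FIS,Bou}. The mass and the energy
\[
\int|u|^2dz,\qquad \int|\nabla_xu|^2+\sum_j\bar uP_j(D_{y_j})u+\frac2{2+\alpha}|u|^{2+\alpha}\,dz
\]
are conserved. The energy is not bounded below at fixed mass if some $P_j$ has odd degree or a negative leading coefficient. The scaling of the principal part leads to the \emph{effective dimension} and the mass-critical power
\begin{equation}\label{eq:dim}
\dd=a+\sum_{j=1}^b\frac2{m_j},\qquad\alpha=\frac4\dd .
\end{equation}
We fix this value of $\alpha$, and put $p=2+\alpha$.

Let us review earlier work. Fibich, Ilan and Schochet \cite{FIS} identified the critical exponent for anisotropic fourth-order dispersion and proved global existence below it. Bouchel \cite{Bou} studied the Cauchy problem and solitary waves with third- and fourth-order terms in one direction. Saut and Segata \cite{SS} described the asymptotic behavior of small solutions. At the critical power, the Strichartz estimates give local solutions, and global solutions for small mass.

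For large mass, the known results concern isotropic dispersion. For the Laplacian in dimensions $d\ge3$, scattering is due to Tao, Visan and Zhang \cite{TVZ1} for radial data and to Dodson \cite{Dod} in general. Pausader and Shao \cite{PS} treated the defocusing fourth-order equation in dimensions $d\ge5$. Recent developments include a new proof for the classical equation \cite{Wang}, the Hartree equation \cite{MMRZ} and inverse-square potentials \cite{Inv}. To our knowledge, scattering for large data has not been proved for any equation \eqref{eq:NLS} at the critical power. When the energy is indefinite, we do not know of a global existence result even for smooth data.

By a solution on an interval $I$ we mean a function in $C(I;L^2)\cap L^p_{\rm loc}(I;L^p)$ which satisfies Duhamel's formula. Let $S(t)$ be the linear propagator. A global solution \emph{scatters} if $S(-t)u(t)$ has limits in $L^2$ as $t\to\pm\infty$.

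\begin{thm}\label{thm:main}
Let $\dd>2$. For every $u_0\in L^2(\R^d)$, \eqref{eq:NLS} has a unique global solution. It scatters, and
\[
\|u\|_{L^p(\R\times\R^d)}\le C(\|u_0\|_{L^2}).
\]
The function $C$ depends only on $a$ and on the leading terms of the $P_j$. The map $u_0\mapsto u\in L^\infty_tL^2_z\cap L^p_{t,z}$ is Lipschitz on bounded sets.
\end{thm}

The condition $\dd>2$ holds whenever $a\ge2$. In particular, the theorem applies in $\R^3$ to
\[
i\partial_tu+\Delta u+i\beta\partial_3^3u+\gamma\partial_3^4u=|u|^\alpha u,\qquad\beta,\gamma\in\R,
\]
with $\alpha=8/5$ if $\gamma\ne0$, and $\alpha=3/2$ if $\gamma=0\ne\beta$. For $\gamma>0$ the nonlinearity is focusing relative to the fourth-order term, and yet there is no mass threshold. Our proof uses the endpoint Strichartz estimate and does not cover $\dd\le2$. Thus the planar case $a=b=1$ is left open.

The main point is that a single defocusing second-order direction rules out a minimal counterexample. We follow the concentration-compactness scheme of \cite{KM,TVZ2}, and Dodson's strategy \cite{Dod} of combining a long-time Strichartz estimate with a truncated interaction Morawetz estimate. We carry out both steps in the variable $x_1$ only, using the one-dimensional identity of \cite{PV,CGT}, from which the other variables drop out. Differences in $x_1$ replace the Littlewood--Paley induction of \cite{Dod}; increments in time are used for a related purpose in \cite{Inv}. Since the energy is not available, frequency cascades are excluded by the sign of the Morawetz action.

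Notation is fixed in Subsection \ref{subsec:not}. Section \ref{sec:str} contains the local theory and the inverse Strichartz estimate, and Section \ref{sec:ap} constructs almost periodic solutions. The long-time estimate is proved in Section \ref{sec:long}. Section \ref{sec:mor} contains the Morawetz estimate and the proof of Theorem \ref{thm:main}.

\subsection{Notation}\label{subsec:not}
A modulation in $y$, a moving frame and a phase rotation reduce us to
\[
P_j(\eta)=c_j\eta^{m_j}+\sum_{k=2}^{m_j-2}\mu_{jk}\eta^k.
\]
We fix the $c_j\ne0$ and treat $\mu=(\mu_{jk})$ as a parameter. The propagator is then written $S_\mu(t)$, and a datum is a pair $(\mu,f)$. Set $F(u)=|u|^\alpha u$ and
\[
r=\frac{2\dd}{\dd-2},\qquad X(I)=L^\infty_tL^2_z\cap L^2_tL^r_z(I\times\R^d)\subset L^p(I\times\R^d).
\]
We abbreviate $L^p(I\times\R^d)$ to $L^p(I)$.

Let $\Lambda_\lambda z=(\lambda x,(\lambda^{2/m_j}y_j)_j)$. Let $G$ be the group of unitary operators
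\[
gf(z)=e^{i\theta+i\xi\cdot x}\lambda^{\dd/2}f(\Lambda_\lambda(z-z_0)),\qquad\xi\in\R^a,\ z_0\in\R^d,\ \lambda>0.
\]
It acts on data by $g(\mu,f)=(\mu^\lambda,gf)$, where $\mu^\lambda_{jk}=\lambda^{2-2k/m_j}\mu_{jk}$. If $u$ solves the equation with datum $(\mu,f)$, then
\[
\mathcal T_gu(t,z)=e^{i\theta+i\xi\cdot x-it|\xi|^2}\lambda^{\dd/2}u\bigl(\lambda^2t,\Lambda_\lambda(z-z_0-(2t\xi,0))\bigr)
\]
solves it with datum $g(\mu,f)$. This map preserves the norms of $X$ and $L^p$. Time reversal $u\mapsto\bar u(-t,x,-y)$ is also a symmetry. Note that
\begin{equation}\label{eq:disl}
g_nf\rightharpoonup0\quad\text{if $g_n$ leaves every compact subset of $G$.}
\end{equation}
Finally, let $[\eta]=\max_j|\eta_j|^{m_j/2}$ and $[\mu]=\max|\mu_{jk}|^{1/(2-2k/m_j)}$, so that $[\mu^\lambda]=\lambda[\mu]$. We write $\tau_hf(z)=f(z+he_1)$ for translation in $x_1$.

\section{Strichartz estimates and their inverse}\label{sec:str}
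The kernel of $S_\mu(t)$ is a tensor product. By van der Corput's lemma it is $O(|t|^{-\dd/2})$, uniformly in $\mu$. Since $\dd>2$, the theorem of Keel and Tao \cite{KT} gives
\begin{equation}\label{eq:str}
\Bigl\|S_\mu(t)f+\int_0^tS_\mu(t-s)(H_1+H_2)(s)\,ds\Bigr\|_X\lesssim\|f\|_2+\|H_1\|_{L^{p'}}+\|H_2\|_{L^2_tL^{r'}_z}.
\end{equation}
We also have $|F(u)-F(v)|\lesssim(|u|+|v|)^\alpha|u-v|$. The usual local theory follows from these two bounds, uniformly in $\mu$, see \cite{TVZ2,KV}. Maximal solutions exist, are unique and conserve mass. A solution with finite $L^p$ norm on its lifespan in one time direction is global and scatters in that direction. Moreover:
\begin{itemize}
\item[(a)] If $t_0\in I$ and $\eps=\|S_\mu(t-t_0)f\|_{L^p(I)}$ is small, then the solution with $u(t_0)=f$ exists on $I$, and $\|u-S_\mu(t-t_0)f\|_{X(I)}\lesssim\eps^{1+\alpha}$.
\item[(b)] Suppose that $\tilde u$ solves the equation on $I$ up to an error $e$, that $\|\tilde u\|_{L^p(I)}\le A$, and that $\eps=\|e\|_{L^{p'}(I)}+\|\tilde u(t_0)-f\|_2\le\eps_0(A)$. Then the solution with $u(t_0)=f$ exists on $I$, and $\|u-\tilde u\|_{X(I)}\le C(A)\eps$.
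\end{itemize}
Hence only the $L^p$ bound in Theorem \ref{thm:main} requires proof.

\begin{lem}\label{lem:cont}
Let $(\mu_n,f_n)\to(\mu,f)$. Then $S_{\mu_n}f_n\to S_\mu f$ in $L^p(\R)$. If the solution $u$ with datum $(\mu,f)$ belongs to $L^p(I)$, then the solutions with data $(\mu_n,f_n)$ converge to $u$ in $L^p(I)$ and in $L^\infty_{\rm loc}(I;L^2)$.
\end{lem}
\begin{proof}
The free and the Duhamel operators are uniformly bounded by \eqref{eq:str}. Consider data and forcing terms whose spatial Fourier transforms are test functions. For these, the outputs converge in every $H^s$, locally uniformly in $t$, and are $O(\langle t\rangle^{-2/p})$ in $L^p_z$. By dominated convergence and density, the operators converge strongly in the stated spaces. Therefore
\[
\tilde u_n=S_{\mu_n}(t)f_n-i\int_0^tS_{\mu_n}(t-s)F(u(s))\,ds
\]
converges to $u$. It solves the $n$-th equation up to the error $F(u)-F(\tilde u_n)$, and (b) applies.
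\end{proof}

The next result reduces concentration for $S_\mu$ to concentration for the Schr\"odinger equation on $\R^a$. For another reduction of an anisotropic estimate to the Schr\"odinger equation in fewer variables, see \cite[Theorem 2.1]{HK}.

\begin{prop}\label{prop:inv}
Suppose that $\|f_n\|_2\lesssim1$ and $\|S_{\mu_n}f_n\|_{L^p(\R)}\gtrsim1$. After passing to a subsequence and applying elements of $G$ to $(\mu_n,f_n)$, the sequence $\mu_n$ converges, and $S_{\mu_n}(t_n)f_n\rightharpoonup\phi\ne0$ for some $t_n\in\R$.
\end{prop}
\begin{proof}
We omit the index $n$ in the first three steps.

\emph{Step 1: one frequency in $y$.} Let $\chi(\eta)$ be smooth, equal to $1$ for $[\eta]\le1$ and supported in $[\eta]\le2$. Let $\chi_M$ be its anisotropic dilate to $[\eta]\le2M$. Let $M_0$ be the least dyadic number with $M_0\ge[\mu]$, and $M_0=0$ if $\mu=0$. Put $\Pi_M=(\chi_M-\chi_{M/2})(D_y)$ for $M>M_0$, and $\Pi_{M_0}=\chi_{M_0}(D_y)$ if $M_0>0$.

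Rescale so that $M=1$. On the support of $\Pi_1$ we then have $\frac12\le\max([\eta],[\mu])\le2$. If $P_j^{(k)}(\eta_j)=0$ for all $j$ and all $2\le k<m_j$, then $\eta=0$ and $\mu=0$. By compactness, the support is thus covered by $O(1)$ small cubes, on each of which one such derivative is bounded away from zero. Apply van der Corput's lemma to each factor of a product cutoff. For some $\dd'>\dd$ this gives
\begin{equation}\label{eq:disp}
\|S_\mu(t)\Pi_1^2\|_{L^1\to L^\infty}\lesssim\min(|t|^{-a/2},|t|^{-\dd'/2}).
\end{equation}
By $TT^*$, the operator $S_\mu\Pi_1$ maps $L^2$ to $L^s_{t,z}$ for $2+4/\dd'\le s\le2+4/a$. This interval contains $p$ in its interior.

Set $u_M=S_\mu\Pi_Mf$, and let $f_M$ be the frequency restriction of $f$ to the support of $\Pi_M$. For $1/s_\pm=1/p\pm\eps$ with $\eps$ small, scaling and H\"older's inequality yield
\[
b_M:=\max_\pm M^{\pm(\dd+2)\eps}\|u_M\|_{s_\pm}\lesssim\|u_M\|_p^{1/2}\|f_M\|_2^{1/2}\lesssim\|f_M\|_2 .
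\]
Since $(L^{s_+},L^{s_-})_{1/2,p}=L^p$, we have
\[
\|S_\mu f\|_p^p\lesssim\sum_Mb_M^p\lesssim\sup_Mb_M^{p-2}.
\]
Hence $\|u_M\|_p\gtrsim1$ for some $M$. We rescale it to $1$, after which $[\mu]\le1$.

\emph{Step 2: one time interval.} Let $I_l=[l,l+1]$. By \eqref{eq:str} and \eqref{eq:disp}, the operator $(S_\mu\Pi_1)(S_\mu\Pi_1)^*$ maps $L^{p'}(I_{l'})$ to $L^p(I_l)$ with norm $O(\langle l-l'\rangle^{-\beta})$, where $\beta=\dd'(\frac12-\frac1p)>\frac2p$. Choose $\tilde p\in(2,p)$ with $\beta\tilde p>2$. Young's inequality gives $\sum_l\|u_1\|_{L^p(I_l)}^{\tilde p}\lesssim1$. Thus $\|u_1\|_{L^p(I_l)}\gtrsim1$ for some $l$. Replacing $f$ by $S_\mu(l)f$, we assume that $l=0$.

\emph{Step 3: one cube in $y$.} For $l\in\Z^b$ put $h^l(x)=\Pi_1f(x,l)$. The frequencies of $\Pi_1f$ in $y$ lie in $[-2,2]^b$. By the sampling theorem, $\sum_l\|h^l\|_2^2\lesssim1$ and
\[
u_1(t,x,y)=\sum_l(e^{it\Delta}h^l)(x)\,\varphi_t(y-l),
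\]
where $\varphi_t$ is bounded in the Schwartz class for $t\in[0,1]$. Let $\beta_l$ be the norm of $e^{it\Delta}h^l$ in $L^p([0,1]\times\R^a)$. Then $\sum\beta_l^p\gtrsim1$. Also $\beta_l\lesssim\|h^l\|_2$, because $2<p<2+4/a$. Hence some $\beta_l$ is $\gtrsim1$, and we denote the corresponding function by $h_n$.

\emph{Step 4: concentration in $x$.} We use the profile decomposition in $L^2(\R^a)$ \cite{MV,CK,BV}. Along a subsequence,
\[
h_n=\sum_{i\le J}g_n^ie^{is_n^i\Delta}\phi^i+r_n^J,\qquad\lim_{J\to\infty}\limsup_{n\to\infty}\|e^{it\Delta}r_n^J\|_{L^{2+4/a}(\R\times\R^a)}=0.
\]
Here $g_n^i$ consists of a phase, a modulation, a translation and a dilation to frequency $\lambda_n^i$. The function $\phi^i$ is the weak limit of $(g_n^ie^{is_n^i\Delta})^{-1}h_n$, and the $r_n^J$ are bounded in $L^2$. By H\"older's inequality, the remainders are negligible in $L^p([0,1]\times\R^a)$.

Let $\gamma=a(p-2)/2\in(0,2)$. For a Schwartz profile, the $p$-th power of the norm in that space is
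\[
\lesssim\lambda_n^{\gamma-2}\int_{s_n}^{s_n+\lambda_n^2}\langle t\rangle^{-\gamma}\,dt.
\]
This tends to $0$ if $|\log\lambda_n|+|s_n|\to\infty$. By density, the norm tends to $0$ for every such profile in $L^2$. Consequently some nonzero profile has $\log\lambda_n$ and $s_n$ bounded along a subsequence. After a modulation and a translation, $h_n$ therefore has a nonzero weak limit. Now $h_n$ arises from $f_n$ by integration in $y$ against a translate of one of two fixed Schwartz functions. The claim follows, since elements of $G$ with $\lambda=1$ commute with $S_\mu(t)$ up to a translation and a phase.
\end{proof}

\begin{lem}\label{lem:weak}
Let $\mu_n\to\mu$, $r_n\rightharpoonup0$ and $s_n\to s_*\in[-\infty,\infty]$. Suppose that the solutions $v_n$ with $v_n(s_n)=S_{\mu_n}(s_n)r_n$ are global and bounded in $L^p(\R)$. Then $v_n\to0$ in $L^2_{\rm loc}(\R^{1+d})$.
\end{lem}
\begin{proof}
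Consider first a free solution whose frequencies $\zeta$ satisfy $|\zeta_l|\ge R\gg1$ in some coordinate $z_l$. Plancherel's theorem in $t$ and in the other coordinates gives the local smoothing estimate \cite{KPV}
\begin{equation}\label{eq:smooth}
\|S_\mu f\|_{L^\infty_{z_l}L^2}\lesssim R^{-1/2}\|f\|_2 .
\end{equation}
If $z_l=x_1$, this holds for all $R>0$ and all $\mu$. By \eqref{eq:smooth} and the Arzel\`a--Ascoli theorem, free solutions with bounded data are precompact in $L^2_{\rm loc}$.

Split a compact time interval into $k$ pieces on which $\|F(v_n)\|_{p'}\lesssim k^{-1/p'}$. On each piece, $v_n$ is within $O(k^{-1/p'})$ of a free solution in $L^\infty_tL^2_z$. Hence $(v_n)$ is precompact in $L^2_{\rm loc}$ as well.

Let $v\in L^p$ be a limit of a subsequence, so that $F(v_n)\rightharpoonup F(v)$ in $L^{p'}$. Test Duhamel's formula against a Schwartz function and use Lemma \ref{lem:cont}. This gives $v(t)=-i\int_{s_*}^tS_\mu(t-s)F(v(s))\,ds$. Thus $\|v\|_{L^p(I)}\lesssim\|v\|_{L^p(I)}^{1+\alpha}$ for every interval $I$ with endpoint $s_*$. By continuity in the other endpoint, $v=0$.
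\end{proof}

\section{Compactness and almost periodic solutions}\label{sec:ap}
Let $L(m)$ be the supremum of $\|u\|_{L^p(I)}$ over all $\mu$, all compact intervals $I$ and all solutions on $I$ with $\|u\|_2^2\le m$. Let $m_c=\sup\{m:L(m)<\infty\}$, which is positive by (a). We assume that $m_c<\infty$ and seek a contradiction.

\begin{prop}\label{prop:PS}
Let $u_n$ be solutions with data $(\mu_n,f_n)$ and $\limsup\|f_n\|_2^2\le m_c$. Suppose that their $L^p$ norms tend to infinity both for $t>0$ and for $t<0$. Then, modulo $G$, a subsequence of the data converges to a datum of mass $m_c$.
\end{prop}
\begin{proof}
By (a), Proposition \ref{prop:inv} applies. After a time translation we may assume that the data are given at times $s_n\to s_*\in[-\infty,\infty]$, and that
\[
f_n=u_n(s_n)=S_{\mu_n}(s_n)(\phi+r_n),\qquad r_n\rightharpoonup0,\quad\phi\ne0,\quad\mu_n\to\mu .
\]
In particular, $\limsup\|r_n\|_2^2\le m_c-\|\phi\|_2^2$.

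Suppose that $\|\phi\|_2^2<m_c$. Let $v_n$ and $w_n$ be the solutions which equal $S_{\mu_n}(s_n)r_n$ and $S_{\mu_n}(s_n)\phi$ at time $s_n$. For large $n$ they are global and bounded in $L^p$.

The sequence $(w_n)$ is precompact in $L^p$. If $s_*$ is finite, this follows from Lemma \ref{lem:cont}. If $s_*=-\infty$, then (a) shows that $\|w_n(-T)-S_{\mu_n}(-T)\phi\|_2$ is small for large $T$, uniformly for large $n$. By (b), $w_n$ is close in $L^p$ to the solution which equals $S_{\mu_n}(-T)\phi$ at time $-T$. For fixed $T$, the latter solutions converge by Lemma \ref{lem:cont}. The case $s_*=\infty$ is symmetric.

By Lemma \ref{lem:weak} and interpolation, $v_n\to0$ in $L^s_{\rm loc}$ for all $s<p$. Approximating $w_n$ by bounded functions of compact support, we obtain
\[
\|F(v_n+w_n)-F(v_n)-F(w_n)\|_{p'}\lesssim\bigl\||v_n|^\alpha|w_n|+|v_n||w_n|^\alpha\bigr\|_{p'}\to0 .
\]
Now (b) bounds $u_n$ in $L^p$, which is a contradiction.

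Hence $\|\phi\|_2^2=m_c$ and $r_n\to0$. If $s_*=\pm\infty$, then (a) bounds $u_n$ on one side of $s_n$. So $s_*$ is finite, and $f_n$ converges.
\end{proof}

Let $\mathcal B$ be the set of data of mass $m_c$ whose maximal solutions have infinite $L^p$ norm in both time directions. It is invariant under $G$ and under the flow. By Proposition \ref{prop:PS} and Lemma \ref{lem:cont}, it is nonempty and closed, and every sequence in $\mathcal B$ has a subsequence which converges modulo $G$.

Let $(\psi_i)$ be dense in $L^2$, and put
\[
\K_n=\bigl\{(\mu,f)\in\mathcal B:\ |\mu|\le n,\ \max_{i\le n}|\langle f,\psi_i\rangle|\ge1/n\bigr\}.
\]
These sets are compact by \eqref{eq:disl}. Moreover, $\mathcal B=G\K_n$ for some $n$, since a sequence $\kappa_n\in\mathcal B\setminus G\K_n$ could not have a subsequence converging modulo $G$. Fix such a set $\K=\K_n$.

There is $T>0$ such that all solutions with data in $\K$ exist on $[0,T]$, and they form a compact subset of $C([0,T];L^2)\cap L^p$. Let $\Phi$ be the time $T$ map. By \eqref{eq:disl}, the set $\Gamma=\{\gamma\in G:\Phi(\K)\cap\gamma\K\ne\emptyset\}$ is compact. We call a sequence $(\kappa_k,\gamma_k)_{k\in\Z}$ in $\K\times\Gamma$ a \emph{chain} if
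\[
\Phi(\kappa_k)=\gamma_k\kappa_{k+1}\quad\text{for all }k.
\]
The set of chains is compact in the product topology and invariant under shifts. It is nonempty, because one-sided chains exist and can be shifted.

\begin{defn}\label{def:ap}
Let $u\ne0$ be a solution on $\bigcup_{k\in\Z}J_k$, where $J_k=[t_k,t_{k+1}]$. We call $u$ \emph{almost periodic} if there are $T>0$, solutions $u_k$ on $[0,T]$, and $g_k\in G$ with scale $N_k$ and modulation $\xi_k$, such that
\begin{itemize}
\item $|J_k|=TN_k^{-2}$ and $u(t_k+\cdot)=\mathcal T_{g_k}u_k$ on $[0,|J_k|]$;
\item $N_{k+1}\sim N_k$ and $|\xi_{k+1}-\xi_k|\lesssim N_k$;
\item the $u_k$ are bounded in $L^p([0,T])$, and $\{u_k(t):k\in\Z,\,t\in[0,T]\}$ is precompact in $L^2$.
\end{itemize}
\end{defn}

This class is invariant under time reversal. Every chain defines an almost periodic solution. Indeed, let $u_k$ be the solution with datum $\kappa_k$, and let $g_0$ be the identity. We have $\mathcal T_{g_k}u_k(TN_k^{-2})=g_k'u_k(T)$, where $g_k'$ differs from $g_k$ by a translation and a phase. We then define all $g_k$ by the relation $g_{k+1}=g_k'\gamma_k$. In particular, $N_{k+1}/N_k$ is the scale of $\gamma_k$.

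\section{Long-time estimates for differences}\label{sec:long}
Let $u$ be almost periodic. From now on, constants may depend on $u$. For $h\ge0$, define
\[
\omega(h)=\sup_k\sup_{|h'|\le h}\|\tau_{h'}u_k-u_k\|_{X([0,T])}.
\]
This function is bounded, nondecreasing and subadditive. By (b) and precompactness, $\omega(h)\to0$ as $h\to0$. With $B_R$ the ball of radius $R$ in $\R^d$, let
\[
\ell_R(h)=\sup_k\sup_{|h'|\le h}\|\tau_{h'}u_k-u_k\|_{L^2([0,T]\times B_R)}.
\]

\begin{lem}\label{lem:loc}
We have, with a sum over dyadic $M$,
\begin{equation}\label{eq:loc}
\ell_R(h)\lesssim_Rh+\sum_{M\ge1}\min(1,hM)M^{-1/2}\omega(1/M).
\end{equation}
In particular, $\ell_R(h)^2=o(h)$ as $h\to0$.
\end{lem}
\begin{proof}
Let $Q_M$ be the Littlewood--Paley projections in $x_1$. Frequencies $\lesssim1$ contribute $O(h)$. The operator $Q_M$ is an average of the operators $\tau_{h'}-1$ against an $L^1$-normalized Schwartz function of $Mh'$. By subadditivity of $\omega$,
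\[
\|Q_Mu_k(0)\|_2+\|Q_MF(u_k)\|_{L^{p'}([0,T])}\lesssim\omega(1/M).
\]
On frequencies of size $M$, the operator $\tau_h-1$ is given by a convolution kernel of $L^1$ norm $O(\min(1,hM))$. We now apply \eqref{eq:smooth} in $x_1$ to Duhamel's formula. For the integral term we also use the dual Strichartz estimate and the Christ--Kiselev lemma \cite{ChK}, which applies since $p'<2$. This proves \eqref{eq:loc}. The last claim follows from $\omega(0+)=0$.
\end{proof}

Let $\beta_k$ be the first component of $\xi_k$. On $J_k$ we define
\[
u^h=e^{-ih\beta_k}\tau_hu,\qquad v_h=u^h-u.
\]
Then $u^h$ is a solution on $J_k$, and $v_h$ is the image of $\tau_{N_kh}u_k-u_k$ under $\mathcal T_{g_k}$. For $i\le j$, we write
\begin{equation}\label{eq:IK}
I=J_i\cup\dots\cup J_j,\qquad K=\sum_{k=i}^jN_k,\qquad N_*=\min_{i\le k\le j}N_k .
\end{equation}

\begin{prop}\label{prop:long}
There is $R$ such that, whenever $K|h|\le1$,
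\begin{equation}\label{eq:long}
\|v_h\|_{X(I)}\lesssim\omega(N_*|h|)+K|h|+\Bigl(\sum_{k=i}^j\ell_R(N_k|h|)^2\Bigr)^{1/2}.
\end{equation}
\end{prop}
\begin{proof}
Let $\eps>0$. Since $\alpha\dd/2=2$, precompactness provides $R$ such that, for all $k$ and all $|h'|\le1$,
\[
(|u_k|+|\tau_{h'}u_k|)^\alpha\le R\,\mathbf 1_{B_R}+W,\qquad\|W\|_{L^\infty_tL^{\dd/2}_z}\le\eps.
\]
We use $1/r'=1/r+2/\dd$ for $W$, and $L^2(B_R)\subset L^{r'}(B_R)$ for the other term. After applying $\mathcal T_{g_k}$, we obtain
\[
\|F(u^h)-F(u)\|_{L^2(J_k;L^{r'})}\le C\eps\|v_h\|_{L^2(J_k;L^r)}+C_R\,\ell_R(N_k|h|).
\]
These bounds add in $\ell^2$ over $k$.

Inside each $J_k$, the function $v_h$ solves the linear equation with forcing $F(u^h)-F(u)$. At $t_{k+1}$ it has a jump of $L^2$ norm $O(|h|N_k)$. Each jump adds a truncated free solution to Duhamel's formula, and these terms contribute $O(K|h|)$ in $X(I)$. Now apply \eqref{eq:str}, starting from a time in an interval with $N_k=N_*$. For $\eps$ small, the term $C\eps\|v_h\|_{L^2L^r}$, which is finite, can be absorbed.
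\end{proof}

We fix this $R$, write $\ell=\ell_R$, and set
\[
\epsilon(\sigma)=\sigma+\omega(\sigma)+\sup_{0<h\le\sigma}\ell(h)^2/h .
\]
Then $\epsilon(\sigma)\to0$ as $\sigma\to0$. For $K\delta\le1$, \eqref{eq:long} implies
\begin{equation}\label{eq:A}
A^2:=\sup_{|h|\le\delta}\|v_h\|_{X(I)}^2\lesssim\omega(N_*\delta)^2+K\delta\,\epsilon(K\delta).
\end{equation}

\section{Morawetz estimates and the proof of Theorem \ref{thm:main}}\label{sec:mor}
Write $s=x_1$, and let $z'$ denote the other spatial variables. To a function $w(z)$ we associate the densities
\begin{gather*}
\rho(s)=\int|w|^2dz',\qquad q(s)=\im\int\bar w\,\partial_sw\,dz',\\
e(s)=\int|\partial_sw|^2dz',\qquad V(s)=\int|w|^pdz',
\end{gather*}
and the action
\[
\M(w)=\iint\sgn(s-s')\,q(s)\rho(s')\,ds\,ds'.
\]
By antisymmetry, $\M$ is unchanged if $\partial_s$ is replaced by $\partial_s-i\beta$ with $\beta\in\R$.

Fix $0\le\varphi\in C_c^\infty(-1,1)$ with integral $1$, and let $\varphi_\delta=\delta^{-1}\varphi(\cdot/\delta)$. On $J_k$ we set
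\[
w=\int\varphi_\delta(h)u^h\,dh,\qquad\M_\delta(t)=\M(w(t)),\qquad\partial=\partial_s-i\beta_k,\qquad N(t)=N_k .
\]
Since $\partial u^h=\partial_hu^h$, we have
\begin{equation}\label{eq:w}
w-u=\int\varphi_\delta(h)v_h\,dh,\qquad\partial w=-\int\varphi_\delta'(h)v_h\,dh.
\end{equation}
In particular,
\begin{equation}\label{eq:Mbd}
|\M_\delta(t)|\lesssim\|\partial w(t)\|_2\lesssim\delta^{-1}\omega(N_k\delta)\quad\text{on }J_k.
\end{equation}

\begin{prop}\label{prop:mor}
There are $\sigma_0,c,C>0$ with the following property. If $K\delta\le\sigma_0$ in the notation \eqref{eq:IK}, and if $t<t'$ are points of $I$ different from the $t_k$, then
\begin{equation}\label{eq:mor}
\M_\delta(t')-\M_\delta(t)\ge c\int_t^{t'}N^3-CK\epsilon(K\delta)-C\delta^{-1}\omega(N_*\delta)^2 .
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: the identity.} On $J_k$, the function $w$ solves the equation with right-hand side $F(w)+\E$, where
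\[
\E=\int\varphi_\delta(h)\bigl(F(u^h)-F(w)\bigr)\,dh.
\]
By a Galilean transformation, we may compute as if $\beta_k=0$. The part of the linear operator which acts in $z'$ is self-adjoint and commutes with $\partial_s$. It therefore does not contribute to
\begin{align*}
\partial_t\rho&=-2\partial_sq+2\im\int\bar w\E\,dz',\\
\partial_tq&=\partial_s\Bigl(\tfrac12\partial_s^2\rho-2e-\tfrac\alpha pV-\re\int\bar w\E\,dz'\Bigr)+2\re\int\bar\E\,\partial_sw\,dz' .
\end{align*}
These formulas are justified by a frequency cutoff in $z'$, which is removed afterwards. Indeed, all $s$-derivatives of $w$ lie in $X(J_k)$, and those of $F(w)+\E$ lie in $L^{p'}(J_k)$. It follows that
\begin{equation}\label{eq:id}
\frac d{dt}\M_\delta=\int(\partial_s\rho)^2+4(\rho e-q^2)+\frac{2\alpha}p\rho V\,ds+\mathcal R,
\end{equation}
where
\begin{equation}\label{eq:R}
|\mathcal R|\lesssim\int\rho|w||\E|\,dz+\int|\E||\partial w|\,dz+\|\partial w\|_2\int|\im(\bar w\E)|\,dz .
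\end{equation}
By the Cauchy--Schwarz inequality, $\rho e\ge q^2$.

Precompactness shows that a fixed portion of the mass of $u(t)$ lies in an $s$-interval of length $O(1/N_k)$. For small $\sigma_0$ the same holds for $w(t)$, by \eqref{eq:w}. Hence $\|\rho\|_2^2\gtrsim N_k$. Nash's inequality $\|\rho\|_2^3\lesssim\|\rho\|_1^2\|\partial_s\rho\|_2$ now gives
\[
\int(\partial_s\rho)^2ds\gtrsim N_k^3.
\]

\emph{Step 2: the errors.} Put $\tilde v_h=u^h-w$. Then $\int\varphi_\delta\tilde v_h\,dh=0$, and $\|\tilde v_h\|_{X(I)}\lesssim A$ for $|h|\le\delta$. Define
\[
H=\int\varphi_\delta(h)(|w|+|\tilde v_h|)^\alpha|\tilde v_h|^2\,dh .
\]
We have $|\E|\lesssim\int\varphi_\delta(|w|+|\tilde v_h|)^\alpha|\tilde v_h|\,dh$, and $(|w|+|\tilde v_h|)^\alpha$ is bounded in $L^\infty_tL^{\dd/2}_z$. Together with \eqref{eq:w}, this implies
\[
\|H\|_{L^1(I)}\lesssim A^2,\qquad\|\E\|_{L^2(I;L^{r'})}\lesssim A,\qquad\|\partial w\|_{L^2(I;L^r)}\lesssim\delta^{-1}A.
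\]
The second term in \eqref{eq:R} thus contributes $O(\delta^{-1}A^2)$.

For the third term, we use the vanishing mean of $\tilde v_h$ to write
\[
\im(\bar w\E)=\int\varphi_\delta(h)\bigl(|w+\tilde v_h|^\alpha-|w|^\alpha\bigr)\im(\bar w\tilde v_h)\,dh .
\]
Considering the cases $|\tilde v_h|\le|w|/2$ and $|\tilde v_h|>|w|/2$ separately, we find that $|\im(\bar w\E)|\lesssim H$. Since $\|\partial w\|_2\lesssim\delta^{-1}$, the contribution is again $O(\delta^{-1}A^2)$.

For the first term, Young's inequality gives $|w||\E|\le\eps|w|^p+C_\eps H$. For small $\eps$, the first part is absorbed by the term $\rho V$ in \eqref{eq:id}. The second contributes $O(\delta^{-1}A^2)$, because $\|\rho\|_\infty\le2\|w\|_2\|\partial w\|_2\lesssim\delta^{-1}$. By \eqref{eq:A}, all these errors are of the size allowed in \eqref{eq:mor}.

\emph{Step 3: the jumps.} Let $w^\pm$ be the one-sided limits of $w$ at $t_{k+1}$, and keep $\partial=\partial_s-i\beta_k$. Let $\zeta$ be the frequency dual to $s$, shifted by $\beta_k$. The functions $w^-$ and $w^+$ arise from $u(t_{k+1})$ through the multipliers $m(\delta\zeta)$ and $m(\delta\zeta-\delta(\beta_{k+1}-\beta_k))$, where $m$ is a fixed Schwartz function. Averaging $\|v_h\|_2^2$ over $|h|\le\delta$ shows that
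\[
\|\min(1,\delta|\zeta|)\,\widehat u(t_{k+1})\|_2\lesssim\omega(N_k\delta).
\]
Since $|\beta_{k+1}-\beta_k|\lesssim N_k$, we obtain
\begin{gather*}
\|w^+-w^-\|_2\lesssim\delta N_k,\qquad\|\partial w^\pm\|_2\lesssim\delta^{-1}\omega(N_k\delta),\\
\|\partial(w^+-w^-)\|_2\lesssim N_k\omega(N_k\delta).
\end{gather*}
Hence $|\M(w^+)-\M(w^-)|\lesssim N_k\omega(N_k\delta)$. The sum over $k$ is $O(K\epsilon(K\delta))$.
\end{proof}

\begin{cor}\label{cor:sum}
For every almost periodic solution there is $C$ such that
\begin{equation}\label{eq:sum}
\sum_{k=i}^jN_k\le C(N_i+N_j)\quad\text{for all }i\le j.
\end{equation}
\end{cor}
\begin{proof}
We have $\int_IN^3=TK$. Fix $\sigma\le\sigma_0$ with $C\epsilon(\sigma)\le cT/2$ in \eqref{eq:mor}, and take $\delta=\sigma/K$. Let $t$ and $t'$ tend to the endpoints of $I$. By \eqref{eq:Mbd} and the boundedness of $\omega$, we get
\[
\sigma\lesssim\omega\bigl(\sigma\max(N_i,N_j)/K\bigr).
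\]
Since $\omega(0+)=0$, the ratio $\max(N_i,N_j)/K$ is bounded from below.
\end{proof}

It remains to exclude a cascade to low frequencies. Such a solution has to spread out, whereas the sign of its action says that it contracts.

\begin{prop}\label{prop:cascade}
There is no almost periodic solution with $N_k\to0$ as $k\to\infty$.
\end{prop}
\begin{proof}
Letting $j\to\infty$ in \eqref{eq:sum} gives $\sum_{k\ge i}N_k\le CN_i$ for all $i$. These tail sums therefore decay geometrically, and for some $\vartheta<1$,
\begin{equation}\label{eq:geo}
N_k\le C\vartheta^{k-i}N_i\qquad(k\ge i).
\end{equation}

\emph{Step 1: regularity.} Apply \eqref{eq:long} with the shift $h/N_i$, and let $j\to\infty$, so that $N_*\to0$. For small $h>0$ this yields
\[
\omega(h)\lesssim h+\Bigl(\sum_{k\ge0}\ell(C\vartheta^kh)^2\Bigr)^{1/2}.
\]
Thus $\ell(h)\lesssim h^\gamma$ implies $\omega(h)\lesssim h^\gamma$ whenever $0<\gamma\le1$. We start from $\ell(h)\lesssim h^{1/2}$ and alternate this implication with \eqref{eq:loc}. In turn we obtain $\omega(h)\lesssim h^{1/2}$, then $\ell(h),\omega(h)\lesssim h^{3/4}$, and finally $\ell(h),\omega(h)\lesssim h$. Consequently,
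\begin{equation}\label{eq:H1}
\|(\partial_s-i\beta_k)u(t)\|_2\lesssim N_k\quad\text{on }J_k.
\end{equation}

\emph{Step 2: the sign of the action.} By \eqref{eq:H1}, $\M_\delta(t)\to\M(u(t))$ as $\delta\to0$. For fixed $I$, both errors in \eqref{eq:mor} tend to $0$, since $\omega(h)\lesssim h$. Hence $\M(u(t))$ is nondecreasing outside the set $\{t_k\}$. It is $O(N_k)$ on $J_k$, and $N_k\to0$. Therefore $\M(u(t))\le0$ for almost every $t$.

\emph{Step 3: the width.} Let $\rho$ and $q$ now be the densities of $u$, so that $\partial_t\rho=-2\partial_sq$. For $B\ge1$ and $j\ge1$, define
\[
\mathcal W(t)=\iint\min\bigl(|s-s'|,B/N_j\bigr)\rho(t,s)\rho(t,s')\,ds\,ds' .
\]
On $J_k$, antisymmetry gives
\[
\mathcal W'=4\M(u)-4\iint_{|s-s'|>B/N_j}\sgn(s-s')\,(q-\beta_k\rho)(s)\rho(s')\,ds\,ds' .
\]
Let $\Theta(B)^2$ be the supremum of $\iint_{|s-s'|>B}\rho(s)\rho(s')\,ds\,ds'$ over the mass densities of all $u_k(t)$. By precompactness, $\Theta(B)\to0$ as $B\to\infty$.

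For $k<j$, \eqref{eq:geo} gives $N_k/N_j\ge1/C$. Step 2, \eqref{eq:H1} and the Cauchy--Schwarz inequality then imply $\mathcal W'\lesssim N_k\Theta(B/C)$ on $J_k$. We integrate and use \eqref{eq:geo} once more to get
\[
N_j\mathcal W(t_j)\le N_j\mathcal W(t_0)+C'\Theta(B/C)\sum_{0\le k<j}\frac{N_j}{N_k}\le N_j\mathcal W(t_0)+C''\Theta(B/C).
\]
The left-hand side is at least $\iint\min(|s-s'|,1)\rho(s)\rho(s')\,ds\,ds'$, formed with the density of $u_j(0)$. By precompactness and mass conservation, this is bounded below by some $c_0>0$ independent of $j$ and $B$. Choose $B$ such that $C''\Theta(B/C)<c_0/2$. By dominated convergence, $N_j\mathcal W(t_0)\to0$ as $j\to\infty$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $m_c<\infty$. Take a chain and the associated almost periodic solution, for which $N_0=1$.

If $(N_k)_{k\ge0}$ is bounded, then it is summable by \eqref{eq:sum}. This contradicts Proposition \ref{prop:cascade}.

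Otherwise there are $j_n\to\infty$ with $N_{j_n}\ge1$, and \eqref{eq:sum} gives
\[
\sum_{k=0}^{j_n}N_k\le2CN_{j_n}.
\]
Shift the chain by $j_n$ and pass to a convergent subsequence. The ratios $N_{k+1}/N_k$ depend continuously on the chain. Hence the limit defines an almost periodic solution with $\sum_{k\le0}N_k\le2C$. Its time reversal contradicts Proposition \ref{prop:cascade}.

Thus $m_c=\infty$, which is the asserted $L^p$ bound, uniformly in $\mu$. Global existence and scattering follow from the local theory, and the Lipschitz dependence follows from (b).
\end{proof}

\end{document}
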